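# Noncollapsed limits of Einstein 5-manifolds are orbifolds outside a countable set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a noncollapsed Gromov–Hausdorff limit of Einstein 5-manifolds is a smooth Einstein orbifold outside a closed countable set. This is the codimension-five conjecture of Huang and Ozuch in dimension five. The main step shows that two nearby points with tangent cone $\mathbb R\times\mathbb R^4/\Gamma$ are joined by a geodesic of orbifold points. It rests on a convexity property of the Gram matrix of two Hessians.

## 1. Introduction

An *Einstein limit* is a pointed Gromov–Hausdorff limit $X$ of complete Einstein 5-manifolds with bounded Einstein constants and $\operatorname{vol}B_1(p_i)\ge v>0$. We write $\lambda$ for the limiting Einstein constant and $\Theta(p)\le1$ for the volume density at $p$.

Throughout, $\Gamma\subset O(4)$ is a nontrivial finite group acting freely on $S^3$, and
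$$C_\Gamma=\mathbb R\times\mathbb R^4/\Gamma,\qquad \theta=1/|\Gamma|.$$
An *orbifold point* is a regular point, or a point with a neighbourhood isometric to $(B,g)/\Gamma$, where $g$ is a smooth $\Gamma$-invariant Einstein metric on a ball $B$ about $0\in\mathbb R\times\mathbb R^4$.

### Previous results

In dimension four, noncollapsed Einstein limits are orbifolds, by Anderson [An1], Bando–Kasue–Nakajima [BKN], Tian [Ti] and Cheeger–Naber [ChN]. In every dimension the singular set has codimension at least four [ChN] and is rectifiable (Jiang–Naber [JN]). Tangent cones with smooth cross-section are unique (Colding–Minicozzi [CM]). Polarized Kähler–Einstein limits are algebraic varieties (Donaldson–Sun [DS]).

The best result in dimension five is due to Huang and Ozuch [HO]. They prove that a tangent cone $C_\Gamma$ is unique, and that a curve of points with tangent cone $C_\Gamma$ is a geodesic of orbifold points. They confine the non-orbifold points to countably many points and countably many bi-Lipschitz copies of nowhere dense subsets of $\mathbb R$. This allows Cantor sets, even of positive length. They conjecture that the non-orbifold set is countable.

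### New results

**Theorem A.** *Every Einstein limit of dimension five is a smooth Einstein orbifold outside a closed countable set.*

In particular, the singular set consists of countably many geodesics and countably many points, and the curvature is locally bounded outside a closed countable set.

Using pointed Gromov–Hausdorff distance, put
$$\alpha_0(z,r)=r^{-1}d_{GH}\big(B_r(z),B_r^{C_\Gamma}(0)\big),\qquad \alpha(z,r)=\inf_{o\in C_\Gamma}r^{-1}d_{GH}\big(B_r(z),B_r^{C_\Gamma}(o)\big).$$

**Theorem B.** *For each $\Gamma$ there is $\delta>0$ with the following property. Let $p,q$ be points of an Einstein limit at distance $d>0$, with*
$$\Theta(p),\Theta(q)\le\theta,\qquad |\lambda|d^2\le\delta,\qquad\alpha_0(p,100d)\le\delta.$$
*Then $p$ and $q$ are the ends of a geodesic arc of orbifold points with group $\Gamma$.*

**Theorem C.** *Suppose one tangent cone at $p$ is $C_\Gamma$. Then, near $p$, the set $\{\Theta\le\theta\}$ consists of $p$ and at most two geodesic arcs of orbifold points ending at $p$. If there are two arcs, $p$ is an orbifold point.*

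Huang and Ozuch ask whether accumulating singular points must lie on a singular curve. Theorem C says that they do when the points and their limit have the same group. Our proofs do not use the results of [HO], or any classification of Ricci-flat ALE spaces. We do not prove that the exceptional set is discrete, and we do not treat dimensions above five.

### Method

Colding's monotonicity formulas [Co] measure the distance to a cone by the Hessian of $b^2$, where $b^{2-n}$ is the Green function. Park [P] bounds this Hessian pointwise, under assumptions that include a sign on sectional curvature.

We use its Poisson analogue $\nabla^2\varphi_2-g$, where $\Delta\varphi_2\approx5$, together with the Hessian of an almost harmonic function $\varphi_1$. The Gram matrix of these two tensors is nonnegative without any curvature assumption. If the region between $p$ and $q$ is not an orbifold, this matrix concentrates on the segment after a smooth background is subtracted. One entry $U$ of the limit plays the role of the fourth power of the bubble size. We show that $U/x^3$ is convex, and that the conditions at the ends then force $U=0$.

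Several ideas are borrowed. The smooth background is in the spirit of Almgren's center manifold. Section 5 uses the mechanism behind the quadrupole formula of general relativity. The transport argument in Section 7 is in the spirit of Colding–Naber [CoN].

## 2. Standard facts

Einstein limits are closed under rescaling and under noncollapsed limits with bounded $\lambda$. We use the following results.

* **(F1)** Volume is continuous under such limits. Bishop–Gromov comparison and the segment, Poincaré and Sobolev inequalities hold. For $\lambda=0$, the splitting theorem holds and volume cones are metric cones [CC].
* **(F2)** The regular set is open, smooth and Einstein. Convergence is smooth on the regular set of the limit [An2, CC]. Any two regular points are joined by a minimizing geodesic in the regular set [CoN].
* **(F3)** The singular set has dimension at most one. A cone that splits a line is $\mathbb R^5$ or some $C_\Gamma$ [ChN]. Hence a limit with $\lambda=0$ and Euclidean volume growth that splits $\mathbb R^2$ is $\mathbb R^5$.
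* **(F4)** The points at which no tangent cone splits a line form a countable set [CJN].
* **(F5)** Solutions of $\Delta\varphi=f$ satisfy $\sup_{B_r}|\nabla\varphi|\le C\big(r^{-1}\operatorname{avg}_{B_{2r}}|\varphi|+r\sup_{B_{2r}}|f|\big)$ when $|\lambda|r^2\le1$ [J].

By (F3) the singular set has zero capacity. Suppose $\varphi$ and $\Delta\varphi$ are locally Lipschitz, and smooth on the regular set. Multiplying Bochner's identity by squared cutoffs shows that $\nabla^2\varphi\in L^2_{loc}$, and then that the identity holds weakly across the singular set.

We write $\Psi(\eta)$ for quantities tending to $0$ with $\eta$, and $g_0,\Delta_0$ for the Euclidean metric and Laplacian.

## 3. Cones of equal density

The next lemma is a special case of the isolation theorem of [HO]. We give a short independent proof of this case.

**Lemma 3.1.** *There is $\eta_\Gamma>0$ with the following property. If an Einstein limit is a cone with vertex $o$, with $\Theta(o)=\theta$ and $\alpha_0(o,1)\le\eta_\Gamma$, then it is isometric to $C_\Gamma$.*

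*Proof.* The cross-section $Y$ is close to the suspension $S^4/\Gamma$ and has the same volume. Its regular part satisfies $\mathrm{Ric}=3g$. By (F2), the usual volume comparisons apply to $Y$.

Let $v(y,r)\ge\theta$ be the volume ratio relative to $S^4$. For a small fixed $\sigma>0$, consider the statement

$(H_\varepsilon)$: there are $y_\pm\in Y$ with $\operatorname{dist}(y_+,y_-)\ge\pi-\varepsilon$ and $v(y_\pm,\varepsilon)\le\theta+\sigma$.

For fixed $\varepsilon_0$, $(H_{\varepsilon_0})$ holds if $\eta_\Gamma$ is small. We show that $(H_\varepsilon)$ implies $(H_{\varepsilon/2})$ for $\varepsilon\le\varepsilon_0$. It follows that $\operatorname{diam}Y=\pi$, so the cone splits. The lemma then follows from (F3), since there are finitely many conjugacy classes of groups of a given order.

Assume $(H_\varepsilon)$. Then $\theta\le v(y_\pm,r)\le\theta+\sigma$ for all $r\ge\varepsilon$. Consider limits at scale $r$ about $y_\pm$ as $\sigma,\varepsilon_0,\eta_\Gamma\to0$ and $r/\varepsilon\to\infty$. Such a limit is either $S^4/\Gamma$ based at a pole, or a cone whose product with $\mathbb R$ is an Einstein limit. By (F3) such a cone is flat.

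So we can fix the parameters and a large $K$ such that, outside the balls $B_{K\varepsilon}(y_\pm)$, the space $Y$ is smoothly close to these models at every scale. Patch the sine of the distance to $\{y_\pm\}$ over dyadic annuli. This gives a smooth function $\varrho$ such that $\varrho^2|W|$ is small, where $W$ is the Weyl tensor, and
$$(\Delta-2)\varrho^{-5/3}\le-\tfrac14\varrho^{-11/3}.$$
Indeed, on $S^4$ this inequality holds with $\frac13$ in place of $\frac14$.

The refined Kato inequality [GL] gives, for either local orientation and wherever $W^+\neq0$,
$$\Delta|W^+|^{1/3}\ge(2-C|W|)\,|W^+|^{1/3}.$$
On the two inner boundaries $|W|\le C\varepsilon^{-2}$. The maximum principle therefore yields $|W|^{1/3}\le C\varepsilon\varrho^{-5/3}$. By elliptic estimates, $|W|+|\nabla W|\le C\varepsilon^3$ near the equator.

The operator $\Delta+3$ is invertible on $S^3/\Gamma$, because $\Gamma$ fixes no nonzero vector. So the equator perturbs to a separating minimal hypersurface $\Sigma$ that is almost round. Simons' identity gives
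$$\tfrac12\Delta|\mathrm{II}|^2\ge|\mathrm{II}|^2-C\varepsilon^3|\mathrm{II}|,$$
so $|\mathrm{II}|\le C\varepsilon^3$. The scalar curvature of $\Sigma$ is then $6-|\mathrm{II}|^2\ge6-C\varepsilon^6$.

Bray's football theorem [Br] provides $c<1$ such that a closed 3-manifold with scalar curvature at least $6$ and $\mathrm{Ric}\ge2cg$ has volume at most $|S^3|$. Applied to the universal cover of $\Sigma$, it gives $|\Sigma|\le\theta|S^3|(1+C\varepsilon^6)$.

On either side of $\Sigma$, Heintze–Karcher comparison gives
$$\operatorname{vol}\{t_1\le\operatorname{dist}(\cdot,\Sigma)\le t_2\}\le|\Sigma|\int_{t_1}^{t_2}\cos^3t\,dt,\qquad 0\le t_1\le t_2\le\pi/2,$$
and no point is farther than $\pi/2$ from $\Sigma$. Since $\operatorname{vol}Y=\theta|S^4|$, each side contains a point $y'_\pm$ at distance at least $\pi/2-C\varepsilon^{3/2}$ from $\Sigma$. The same comparison gives $v(y'_\pm,\varepsilon/2)\le\theta+C\varepsilon^{1/2}$. For small $\varepsilon_0$, these points satisfy $(H_{\varepsilon/2})$. ∎

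**Corollary 3.2.** *If $\lambda\to0$, $\alpha_0(p,1)\to0$ and $\Theta(p)\le\theta$ along a sequence of Einstein limits, then $\sup_{r\le1}\alpha_0(p,r)\to0$.*

*Proof.* By Bishop–Gromov, the volume ratios at $p$ tend to $\theta$ uniformly for $r\le1$. If the claim fails, fix a small $\delta_1<\eta_\Gamma$ and take the largest $r\le 1$ with $\alpha_0(p,r)=\delta_1$. Then $r\to0$. The rescalings converge to a cone of density $\theta$ with $\alpha_0=\delta_1$, contradicting Lemma 3.1. ∎

## 4. Filling in the tube

In Sections 4–7 we consider a sequence of Einstein limits with points $p,q$ such that
$$\operatorname{dist}(p,q)=1,\qquad\lambda\to0,\qquad\sup_{r\le10}\big(\alpha_0(p,r)+\alpha_0(q,r)\big)\to0.\tag{4.1}$$
We omit the sequence index and pass to subsequences freely. The notation $o(1)$ refers to this sequence.

We fix small constants $\kappa,\eta_1,\eta$, in that order. Constants $C$ may depend on $\Gamma$ and $\kappa$, but not on $\eta_1$ or $\eta$. All estimates are uniform in the cells and in the parameter $B$ introduced below.

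### 4.1 The spindle

For $(x,y)\in\mathbb R\times\mathbb R^4$, put
$$\rho=|y|,\qquad\ell=x(1-x),\qquad t=\log\frac{x}{1-x},\qquad\Omega=\{0<x<1,\ \rho<\kappa\ell\}.$$
We write $\partial\Omega$ for the lateral boundary. The *cells* are $\Omega_i=\Omega\cap\{|t-i|<1\}$ for $i\in\mathbb Z$. Let $\ell_i\asymp e^{-|i|}$ be the value of $\ell$ at $t=i$. After dilation by $\ell_i^{-1}$, the cells have uniformly smooth geometry.

Choose a Gromov–Hausdorff approximation to $C_\Gamma$ at unit scale, sending $p$ to $0$ and $q$ to $(1,0)$. At each scale $e^{-i}$, choose approximations centred at $p$ and at $q$. Consecutive ones differ, up to $o(e^{-i})$, by an isometry fixing the centre. Absorb these isometries successively, smooth the maps away from the axis using (F2), and patch them.

The preimage of $\Omega/\Gamma$ is an open set $\mathcal D\subset X$, with a map $\pi_0:\mathcal D\to\Omega/\Gamma$ that is an $o(\ell_i)$-approximation on each cell. If $A\to\infty$ slowly enough, then:

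* over $\{\rho\ge\ell/A^2\}$, the map $\pi_0$ is a diffeomorphism, isometric up to $o(1)$ in every $C^k$ at scale $\rho$;
* $\alpha(z,r)=o(1)$ for $z\in\mathcal D$ and $\ell/A^2\le r\le\ell$, where $\ell$ is evaluated at $\pi_0z$.

**Proposition 4.1.** *Far enough along the sequence, $\mathcal D$ is isometric as a length space to $(\Omega,g_\infty)/\Gamma$, for a smooth $\Gamma$-invariant Einstein metric $g_\infty$.*

The proof ends in Section 7. For $B\ge0$, put
$$s_B=\frac{\ell}{A+B\ell^{1/8}}.$$
Call $B$ *admissible* if $\alpha(z,r)\le\eta$ for all $z\in\mathcal D$ and all $r\in[s_B(\pi_0z),\ell(\pi_0z)]$. All $B\le A$ are admissible.

### 4.2 A linear estimate

For $s=s_B$ or $s=\kappa\ell$, put
$$\rho_s=(\rho^2+s^2)^{1/2},\qquad[f]_k=\sum_{j\le k}\rho_s^j|\partial^jf|.$$
Let $\omega=\ell^as_B^b\cosh(t-t_0)^c$, with $|a|,|b|,|c|\le100$. We have $\Delta_y\rho_s^{-1}\le-\rho_s^{-3}$. Each $x$-derivative of $\omega/\rho_s$ costs only a factor $1/\ell$, up to an absolute constant. Since $\rho_s\le2\kappa\ell$, for small $\kappa$ we get
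$$\Delta_0(\omega/\rho_s)\le-\tfrac12\,\omega/\rho_s^3.\tag{4.2}$$

The maximum principle and Schauder estimates now give the following for the weights used below.

**(D)** The Dirichlet problem $\Delta_0u=f$, $u|_{\partial\Omega}=0$ is uniquely solvable, with uniform bounds, between the Hölder spaces at scale $\rho_s$ defined by $|f|\lesssim\omega/\rho_s^3$ and $|u|\lesssim\omega/\rho_s$. The same holds for systems that are small perturbations of $\Delta_0$ at scale $\rho_s$.

To apply the maximum principle at the tips, add a small multiple of a barrier that is larger there.

### 4.3 Fillings

A *filling of radius $s=s_B$* consists of a smooth $\Gamma$-invariant metric $\hat g$ on $\Omega$ and a map $\pi:\mathcal D\to\Omega/\Gamma$, with the boundary values of $\pi_0$, such that:

**(a)** $\pi$ is a Riemannian isometry from $\pi^{-1}\{\rho>s\}$ onto $(\{\rho>s\},\hat g)/\Gamma$.

**(b)** The coordinates are $\hat g$-harmonic, and $[\hat g-g_0]_3\le\eta_1$.

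**(c)** Suppose $z$ lies over $\{\rho\le10s\}$, and one of $\operatorname{dist}_X(z,z')$ and $\operatorname{dist}_{C_\Gamma}(\pi z,\pi z')$ is at most $100s$. Then they differ by at most $s/10$.

The map need not be continuous on the *core* $\pi^{-1}\{\rho\le s\}$. By (c) and Bishop–Gromov, the core has volume at most $Cs^4$ per unit length.

We first record some consequences. They hold with any small constant in place of $\eta_1$.

**Boundary values.** Every point is within $O(\kappa\ell)$ of the lateral boundary. So $\pi$ and $\pi_0$ differ by $O(\kappa\ell)$, and the corresponding values of $s$ agree within a factor $2$.

Balls of radius much larger than $s$ centred in the core have volume ratio close to $\theta$. Hence the core misses $\pi_0^{-1}\{\rho\ge C\ell/A\}$. On this region the lifted difference $\pi-\pi_0$ vanishes on $\partial\Omega$, has size $O(\ell)$, and has Laplacian $o(1)/\rho$. By (4.2), it is $o(1)\ell^2/\rho$. Therefore $\hat g-g_0=o(1)$ near $\partial\Omega$, in every $C^k$ at scale $\ell$.

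**The background metric.** Put $Z(g)^a=g^{bc}\Gamma^a_{bc}$. By (D) with $s=\kappa\ell$ and the contraction principle, there is a $\Gamma$-invariant solution of the Einstein–DeTurck problem
$$\mathrm{Ric}(\bar g)-\lambda\bar g=\tfrac12\mathrm{Lie}_{Z(\bar g)}\bar g,\qquad\bar g=\hat g\ \text{ on }\partial\Omega.\tag{4.3}$$
It satisfies $\bar g-g_0=o(1)$ on all of $\Omega$, in every $C^k$ at scale $\ell$.

We use the variable $\mathfrak g^{ab}=\sqrt{\det g}\,g^{ab}$. Then $Z=-(\det g)^{-1/2}\operatorname{div}\mathfrak g$, with the Euclidean divergence. In particular $\operatorname{div}\hat{\mathfrak g}=0$. Up to an invertible algebraic factor, the Einstein–DeTurck operator is
$$\mathcal E(\mathfrak g)=g^{cd}\partial_c\partial_d\mathfrak g+Q(\mathfrak g)(\partial\mathfrak g,\partial\mathfrak g)+\lambda Q_0(\mathfrak g).$$
We have $\mathcal E(\bar{\mathfrak g})=0$, and $\mathcal E(\hat{\mathfrak g})$ is supported in $\{\rho\le s\}$. Set
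$$h=\hat{\mathfrak g}-\bar{\mathfrak g}.$$

**Lemma 4.2.** *Every admissible $B$ has a filling of radius $s=s_B$, with $[h]_3\le\Psi(\eta)\,s/\rho_s$.*

*Proof.* Suppose $B$ has a filling and $B'\in[B,2B+A]$ is admissible. Then $s/2\le s'=s_{B'}\le s$. We construct a filling of radius $s'$. The initial case $B=0$ is the same construction, with $\pi_0$ supplying all the charts.

*Step 1: local charts.* Choose points $z_k$ over $\{\rho=2s\}$, spaced by $s$ in the $x$-direction. By admissibility, $B_{10^4s}(z_k)$ has a $C\eta s$-approximation $F_k$ into $C_\Gamma$. By (F2), we may take $F_k$ to be a diffeomorphism at distance at least $s/100$ from the axis, and $\Psi(\eta)$-isometric there in $C^{10}$ at scale $s$.

On $\{\rho>s\}$, the map $F_k\pi^{-1}$ is almost a local isometry. Lift it to the simply connected covers. By compactness, the lift is close to a rigid motion that conjugates $\Gamma$ into itself. Such a motion descends to an isometry of $C_\Gamma$. After composing $F_k$ with an isometry, $F_k\pi^{-1}$ is therefore $\Psi(\eta_1)$-close to the identity at scale $s$. On $\{\rho\ge3s/2\}$ this includes higher derivatives, since the old coordinates are harmonic for an Einstein metric.

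*Step 2: the new orbifold.* Consecutive charts $F_k$ differ by isometries of $C_\Gamma$, up to errors $\Psi(\eta)$. The charts form a chain, so we can absorb these isometries one after another and patch. This gives a single $\Psi(\eta)$-isometric chart $F$ on the shell $s/20\le\rho\circ F\le s/2$, along the whole tube.

Interpolate between the metric of $X$ and $F^*g_0$ on $s/8\le\rho\circ F\le s/4$. Discard the inside and glue in the flat solid tube. We obtain an orbifold $N$. On the modified region, its curvature and first few curvature derivatives are $\Psi(\eta)$ at scale $s$. This bound does not involve $\eta_1$.

*Step 3: harmonic coordinates.* Each $F_k$ is close to an isometry composed with $F$, so it extends almost isometrically across the new tube. Patch these extensions with each other, and with $\pi$ on $\{2s\le\rho\le3s\}$. This identifies $N$ with $\Omega/\Gamma$. The metric is $\Psi(\eta_1)$-close to $g_0$ in $[\,\cdot\,]_6$, and the coordinates $z^a$ are harmonic for $\rho\ge3s$.

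By (D), the problem $\Delta_N\xi^a=-\Delta_Nz^a$, $\xi|_{\partial\Omega}=0$ has an equivariant solution with
$$[\xi]_5\le\Psi(\eta_1)\,s^2/\rho_s.$$
So $z+\xi$ is a diffeomorphism of $\Omega$ and gives harmonic coordinates. Use these to define the new $\pi$ on the unmodified region, and use the $F_k$ on the rest. Near the tube, the new $\pi$ is within $\Psi(\eta_1)s$ of the $F_k$. Thus (a) and (c) hold for $s'$, and $[\hat g-g_0]_4\le\Psi(\eta_1)$.

*Step 4: recovering the constant.* Construct $\bar g$ as above. The difference $h$ vanishes on $\partial\Omega$. It solves a linear system that is a small perturbation of $\Delta_0$, with right side $\mathcal E(\hat{\mathfrak g})$. By Step 2, this right side has size $\Psi(\eta)s/\rho_s^3$. So (D) gives $[h]_3\le\Psi(\eta)s/\rho_s$. Hence $[\hat g-g_0]_3\le\Psi(\eta)+o(1)\le\eta_1$ if $\eta$ is small. ∎

### 4.4 Reduction to one bad ball

Suppose that every $B$ is admissible for some late member of the sequence. Let $B\to\infty$. The metrics $\bar g$ subconverge smoothly on $\Omega$ to a metric $g_\infty$, and $\hat g\to g_\infty$ off the axis. So $g_\infty$ is Einstein.

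By (a)–(c), the maps $\pi$ subconverge to a locally bi-Lipschitz homeomorphism $\mathcal D\to\Omega/\Gamma$, isometric off the axis. Removing a Lipschitz curve does not change the length metric of either space. This proves Proposition 4.1 for that member.

It remains to derive a contradiction when every member of the sequence has an admissible $B\ge A$ for which $2B$ is not admissible. In that case there are $z_*\in\mathcal D$ and $r_*$ with
$$\alpha(z_*,r_*)>\eta,\qquad s_{2B}(\pi_0z_*)\le r_*<s_B(\pi_0z_*).\tag{4.4}$$
Necessarily $r_*<\ell/A^2$, so $B\ell^{1/8}\ge A$ near $z_*$. Fix this $B$ and its filling, and write $\varepsilon=s_B$.

## 5. The sharp outer estimate

Let $E_i$ be the value of $(\varepsilon/\ell)^4$ at $t=i$. Then $E_i\le Ce^{|i-m|/2}E_m$. Norms on a cell are always taken after dilating it to unit size.

**Proposition 5.1.** *On the dilated cell $\Omega_i$,*
$$\int[h]_2^2\le CE_i,\qquad\Big|\int h\cdot\psi\Big|\le CE_i\|\psi\|_{C^{1/2}}\tag{5.1}$$
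*for all $\psi$ supported in $\{|t-i|<1\}$. Moreover, $\mathrm{Ric}(\bar g)-\lambda\bar g=O(E_i)$ in every $C^k$. At any fixed distance from the axis, $h=O(E_i)$ in every $C^k$.*

The linearization of $\mathcal E$ at $\bar{\mathfrak g}$ is $\Delta_0+\mathcal P$, where the coefficients of $\mathcal P$ are $o(1)$ in every $C^k$ at scale $\ell$. Put $f=(\Delta_0+\mathcal P)h$. Taylor's formula gives
$$\rho^2|f|\le C\big(1_{\{\rho\le\varepsilon\}}+[h]_2^2\big).\tag{5.2}$$

The next lemma says that only the second moment of $f$ matters. The reason is that $f$ is almost divergence free, and every 1-jet of a symmetric tensor along a line is the jet of a Lie derivative of $g_0$.

**Lemma 5.2.** *Let $(\mathcal B^j,r)$ be $(W^{j,6},\frac65)$ or $(C^{j,1/2},1)$, and put $e_i=E_i^{1/r}$. Let $\|h\|_i$ be the norm of $h$ as a functional on elements of $\mathcal B^0$ supported in $\{|t-i|<1\}$. Define*
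$$M=\sup_i\|h\|_i/e_i,\qquad M'=\sup_i\|\rho^2f\|_{L^r(\Omega_i)}/e_i.$$
*Then $M\le CM'$.*

*Proof.* Both suprema are finite, since $\inf_i E_i>0$ for fixed $A$ and $B$. Integrals in this proof use the undilated coordinates.

*Step 1: the divergence of $f$.* Near $\partial\Omega$, $h$ solves a homogeneous elliptic system with uniformly smooth coefficients and zero Dirichlet data. So all its scaled derivatives there are $O(Me_i)$.

By (4.3) and the Bianchi identity, the field $\bar Z=Z(\bar g)=(\det\bar g)^{-1/2}\operatorname{div}h$ solves $\bar\Delta\bar Z+\overline{\mathrm{Ric}}(\bar Z)=0$. By (D),
$$\|\ell_i\bar Z\|_{C^j(\Omega_i)}\le C_jMe_i.\tag{5.3}$$
This equation is an $o(1)$ perturbation of the Laplace equation. Hence $|\Delta_0\operatorname{div}h|\le o(1)Me_i\ell_i^{-3}$.

For a vector field $Y$ compactly supported in $\Omega_i$, we obtain
$$\Big|\int f\cdot\partial Y\Big|\le\Big|\int\Delta_0(\operatorname{div}h)\cdot Y\Big|+\Big|\int h\cdot\mathcal P^*\operatorname{sym}\partial Y\Big|\le o(1)Me_i\ell_i^3\,\|Y/\ell_i\|_{\mathcal B^3}.\tag{5.4}$$

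*Step 2: removing the 1-jet.* Let $k$ be a symmetric tensor supported in $\{|t-m|<1\}$, with $\|k\|_{\mathcal B^2}\le1$. We claim that
$$\Big|\int f\cdot k\Big|\le\big(CM'+o(1)M\big)e_m\ell_m^3.\tag{5.5}$$

Let the index $0$ denote the $x$-direction, and let Greek indices denote normal directions. Put $K_{abc}=\partial_ak_{bc}+\partial_bk_{ac}-\partial_ck_{ab}$. Along the axis, solve
$$J_{bc}'=K_{0bc},\qquad Y_c'=J_{0c},$$
starting from zero on the side of $\Omega_m$ away from the nearer tip. Prescribe the normal derivatives
$$\partial_\beta Y_c=J_{\beta c},\qquad\partial_\beta\partial_\gamma Y_c=K_{\beta\gamma c}.$$
For any field $Y$ with this 2-jet, $k-\operatorname{sym}\partial Y$ and its first derivatives vanish on the axis. Between $\Omega_m$ and the nearer tip, the jet is that of a Euclidean Killing field with $|Y|\le C\ell_m$ and $|\partial Y|\le C$.

The functions $(Y,J,K)$ on the axis have regularity $(C^{3,1/2},C^{2,1/2},C^{1,1/2})$ in the Hölder case, and $(W^{7/3,6},W^{4/3,6},W^{1/3,6})$ in the Sobolev case. These are the trace spaces of $\mathcal B^3(\mathbb R^5)$ on a line, and the trace map has a bounded right inverse [JW].

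So the jet extends to a field $Y$ supported in $\{\rho\le\kappa\ell/2\}$, on the cells from $\Omega_m$ towards the tip, with $\|Y/\ell_i\|_{\mathcal B^3(\Omega_i)}\le C\ell_m/\ell_i$.

Apply Taylor's theorem in the Hölder case. In the Sobolev case apply Hardy's inequality in $\mathbb R^4$, which is valid because $6>4$. In both cases, on the dilated cell,
$$\|\rho^{-2}(k-\operatorname{sym}\partial Y)\|_{L^{r'}}\le C\ell_m/\ell_i,$$
where $r'$ is the exponent dual to $r$.

Use this for $\int f\cdot(k-\operatorname{sym}\partial Y)$. Use (5.4) and a partition of unity for $\int f\cdot\partial Y$. The $i$-th cell contributes at most $(CM'+o(1)M)e_i\ell_i^2\ell_m$. These terms decay geometrically towards the tip, which proves (5.5).

*Step 3: duality.* Given $\psi$ supported in $\{|t-m|<1\}$ with $\|\psi\|_{\mathcal B^0}\le1$, solve $\Delta_0k=\psi$, $k|_{\partial\Omega}=0$. Local estimates and (4.2) give $\|k\|_{\mathcal B^2(\Omega_i)}\le C\ell_m^2e^{-20|i-m|}$. Since $h$ and $k$ both vanish on $\partial\Omega$,
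$$\int h\cdot\psi=\int f\cdot k-\int h\cdot\mathcal P^*k.$$
Decompose $k$ into cells and apply (5.5). This gives $M\le CM'+o(1)M$. ∎

*Proof of Proposition 5.1.* On $\{\rho>\varepsilon\}$, $h$ solves a homogeneous elliptic system. Estimates on balls of radius comparable to $\rho$ give, on dilated cells,
$$\int_{\Omega_i}[h]_2^{6/5}\le CE_i+C\int_{|t-i|<2}|h|^{6/5}.$$
Take $r=6/5$. Since $[h]_2\le C\eta_1$, inequality (5.2) gives $M'\le C+C\eta_1M$. For small $\eta_1$, Lemma 5.2 yields $M\le C$. Hence $\int[h]_2^2\le C\int[h]_2^{6/5}\le CE_i$.

Now take $r=1$. By (5.2) and the bound just proved, $M'\le C$. So $M\le C$, which is the second estimate in (5.1). The remaining claims follow from (4.3), (5.3) and elliptic regularity. ∎

## 6. The Hessian Gram matrix and convexity

Interchanging $p$ and $q$ if necessary, assume $x(\pi z_*)\le1/2$. Dilate everything so that $x(\pi z_*)=1$. The axis becomes $(0,L)$, with $L\to L_\infty\in[2,\infty]$, and now $\ell=x(1-x/L)$.

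Put $\varepsilon_*=\varepsilon(1)\to0$ and $E=\varepsilon_*^4$. The inequality following (4.4) gives
$$\varepsilon^4\le CE\,\ell^{7/2}.\tag{6.1}$$

### 6.1 Two functions

The axis is a $\bar g$-geodesic, because it is the fixed set of $\Gamma$. Extend $\bar g$ slightly past $\partial\Omega$ and take Fermi coordinates. Let $\bar x$ be the arclength coordinate measured from $0$, and let $\bar\rho$ be the distance to the axis. Set
$$\bar\varphi_1=\bar x,\qquad\bar\varphi_2=\tfrac12(\bar x^2+\bar\rho^2),\qquad\bar H_1=\bar\nabla^2\bar\varphi_1,\qquad\bar H_2=\bar\nabla^2\bar\varphi_2-\bar g.$$
The tensors $\bar H_\mu$ vanish on the axis and are locally $o(1)$ in every $C^k$.

Let $\chi$ be a cutoff in $\rho/\varepsilon$, equal to $0$ for $\rho\le3\varepsilon$ and $1$ for $\rho\ge4\varepsilon$. Through $\pi$, invariant tensors multiplied by $\chi$ are also defined on $\mathcal D$.

By (c) and a partition of unity at scale $\varepsilon$, an invariant Lipschitz function $\bar\varphi$ on $\Omega$ has a lift $\hat\varphi$ on $\mathcal D$. The lift is linear in $\bar\varphi$ and preserves constants. It equals $\bar\varphi\circ\pi$ for $\rho\ge2\varepsilon$ and has comparable local Lipschitz constants.

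Put $f_\mu=\chi\operatorname{tr}_{\bar g}\bar H_\mu$. Define $\varphi_\mu=\hat\varphi_\mu+v_\mu$, with $v_\mu\in W_0^{1,2}(\mathcal D)$, by
$$\Delta\varphi_1=f_1,\qquad\Delta\varphi_2=5+f_2.$$

To obtain constants independent of the cell $\Omega_m$, we use the *recentred pair*
$$\varphi_1-c_m,\qquad\varphi_2-c_m\varphi_1+\tfrac12c_m^2,$$
where $c_m$ is the value of $\bar x$ at the axis point $t=m$. In the next two lemmas we dilate so that $\ell_m=1$, scaling these functions as length and length squared. We work over $\{|t-m|<2,\ \rho<\kappa\ell/2\}$. On fixed compact sets, the estimates for the original pair follow by linearity.

**Lemma 6.1.** *For either member $\varphi=\hat\varphi+v$ of the recentred pair, $|\nabla\varphi|\le C$ and*
$$\int(v^2+|\nabla v|^2)+\int_{\rho>3\varepsilon}(\rho^{-2}v^2+\rho^2|\partial^2v|^2)\le CE_m.$$
*For compactly supported $\psi$, we have $|\int\chi v\psi|\le CE_m\|\psi\|_{C^1}$. At any fixed distance from the axis, $v=O(E_m)$ in every $C^k$.*

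*Proof.* For $\xi\in W_0^{1,2}(\mathcal D)$,
$$\int\nabla v\cdot\nabla\xi=-\int(\nabla\hat\varphi\cdot\nabla\xi+\xi\Delta\varphi).\tag{6.2}$$
The corresponding right side for $(\bar g,\bar\varphi)$, tested with $\chi\xi$, is zero. Subtracting it bounds (6.2) by
$$C\int e^{|t-m|}\big(|h|+1_{\{\rho\le4\varepsilon\}}\big)\big(|\nabla\xi|+|\xi|/\ell+|\nabla\chi||\xi|\big).$$

Take $\xi=\omega v$, where $\omega$ is the lift of $\cosh(t-m)^{-20}$. Extend $v$ by zero. The Poincaré inequality on balls of radius $4\kappa\ell$ gives
$$\int\omega v^2/\ell^2\le C_0\kappa^2\int\omega|\nabla v|^2,$$
with an absolute constant $C_0$. For small $\kappa$, this absorbs the term containing $\nabla\omega$ on the left of (6.2).

The radial Hardy inequality on the four-dimensional annuli $\{2\varepsilon<\rho<\kappa\ell\}$ requires only that $v$ vanish on the outer boundary. It gives $\int_{\rho>2\varepsilon}\omega v^2/\rho^2\le C\int\omega|\nabla v|^2$, which controls $|\nabla\chi||v|$.

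Now (5.1) yields $\int\omega|\nabla v|^2\le CE_m$. The second derivative bound follows from interior estimates at scale $\rho$. The gradient bound follows from (F5).

For the weak bound, we may assume that $\psi$ is invariant. Solve $\partial_a(\bar{\mathfrak g}^{ab}\partial_bk)=\psi$ with zero boundary values. By (D), the scaled $C^{2,1/2}$ norm of $k$ on $\Omega_i$ is at most $Ce^{-40|i-m|}\|\psi\|_{C^1}$. Put $\xi=\hat k$ in (6.2).

After subtracting the vanishing background expression, the right side consists of terms linear in $h$ with $C^1$ coefficients, terms $O(|h|^2)$, and bounded terms over $\{\rho\le4\varepsilon\}$. By (5.1), it is $O(E_m)\|\psi\|_{C^1}$. By the energy bound and Cauchy–Schwarz, the left side is $-\int\chi v\psi+O(E_m)\|\psi\|_{C^1}$, where the integral is over $\Omega/\Gamma$.

Finally, $\Delta v=O(E_m)$ in every $C^k$ away from the axis. The last claim follows from the weak bound and elliptic regularity. ∎

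**Lemma 6.2.** *Write $\varphi$ for the pair, and let*
$$G=G_0+G_1\cdot\partial\mathfrak g+G_2\cdot\partial^2\varphi.$$
*Here the $G_j$ are smooth functions of $(z,\mathfrak g,\varphi,\partial\varphi)$, compactly supported in $z$. Assume that $G_1$ and $G_2$ vanish when $z$ is on the axis. Then*
$$\Big|\int\chi\,G(\hat{\mathfrak g},\varphi)\,dz-\int G(\bar{\mathfrak g},\bar\varphi)\,dz\Big|\le CE_m\sum_j\|G_j\|_{C^5},$$
*with the norms taken over a bounded range containing the arguments.*

*Proof.* Inserting $\chi$ in the second integral costs $O(E_m)$. Expand about the background. Since $G_1,G_2=O(\rho)$, the remainder is bounded by a multiple of
$$[h]_1^2+v^2+|\partial v|^2+\rho^2|\partial^2v|^2,$$
whose integral is $O(E_m)$.

In the linear terms, integrate by parts until no derivative falls on $h$ or $v$. Then apply the weak bounds in (5.1) and Lemma 6.1. Derivatives of $\chi$ produce integrals of $|h|$, $|\partial v|$ and $|v|/\varepsilon$ over $\{3\varepsilon\le\rho\le4\varepsilon\}$, again because $G_1,G_2=O(\rho)$. These are $O(E_m)$ by Cauchy–Schwarz. ∎

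In particular, integrands whose coefficients are $o(1)$ contribute $o(E_m)$.

### 6.2 The limiting identities

On $\mathcal D$, define
$$H_1=\nabla^2\varphi_1,\qquad H_2=\nabla^2\varphi_2-g,\qquad D_\mu=H_\mu-\chi\bar H_\mu,$$
$$a_{11}=|\nabla\varphi_1|^2-1,\qquad a_{12}=\nabla\varphi_1\cdot\nabla\varphi_2-\varphi_1,\qquad a_{22}=|\nabla\varphi_2|^2-2\varphi_2.$$
Differentiation and Bochner's identity give
$$\nabla a_{\mu\nu}=H_\mu(\nabla\varphi_\nu)+H_\nu(\nabla\varphi_\mu),\qquad\Delta a_{\mu\nu}=2\langle H_\mu,H_\nu\rangle+R_{\mu\nu},\tag{6.3}$$
where
$$R_{\mu\nu}=2\lambda\nabla\varphi_\mu\cdot\nabla\varphi_\nu+\nabla\varphi_\mu\cdot\nabla f_\nu+\nabla\varphi_\nu\cdot\nabla f_\mu+r_{\mu\nu},\qquad(r_{11},r_{12},r_{22})=(0,f_1,2f_2).$$

The background quantities, with $\bar f_\mu=\operatorname{tr}\bar H_\mu$, satisfy the same identities. The only change is an extra term $2(\overline{\mathrm{Ric}}-\lambda\bar g)(\bar\nabla\bar\varphi_\mu,\bar\nabla\bar\varphi_\nu)$ in the second one. The $\bar a_{\mu\nu}$ vanish on the axis and are locally $o(1)$ in every $C^k$.

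Put $\tilde x=\varphi_1$ and $\tilde w=\varphi_2-\frac12\varphi_1^2$. By Lemma 6.1, these converge locally uniformly to $x$ and $w=\rho^2/2$. Take test functions $\psi(x,w)$ compactly supported in $\{0<x<L_\infty,\ w<\kappa^2\ell^2/8\}$. Regard them as functions $\psi(\tilde x,\tilde w)$ on the corresponding compact part of $\mathcal D$, and likewise on the background.

For an expression $G$, write
$$\{G\}=\int_{\mathcal D}G\,d\mathrm{vol}-\int_{\Omega/\Gamma}\bar G\,d\mathrm{vol}_{\bar g}.$$
A first-order expression is bounded on the core, which has volume $O(E)$. So Lemma 6.2 gives $\{G\}=O(E)$ for such expressions.

We have
$$\langle H_\mu,H_\nu\rangle=\langle D_\mu,D_\nu\rangle+\chi\langle H_\mu,\bar H_\nu\rangle+\chi\langle\bar H_\mu,H_\nu\rangle-\chi^2\langle\bar H_\mu,\bar H_\nu\rangle.$$
Lemma 6.2 applies to the last three terms, with $o(1)$ coefficients. It also applies in this way to $R_{\mu\nu}$. Replacing $\chi^2$ by $\chi$, and discarding $\bar f_\mu\nabla\chi$, changes the integrands by $o(1)$ on a set of volume $O(E)$. Subtracting the two Bochner identities therefore gives
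$$2\int\langle D_\mu,D_\nu\rangle\psi=\{a_{\mu\nu}\Delta\psi\}+2\int(\overline{\mathrm{Ric}}-\lambda\bar g)(\bar\nabla\bar\varphi_\mu,\bar\nabla\bar\varphi_\nu)\,\psi+o(E).\tag{6.4}$$

By the chain rule, $\Delta\psi$ is a first-order expression. So the right side is $O(E)$, by Lemma 6.2 and Proposition 5.1.

Apply the same argument to the recentred pair in each dilated cell, and use (6.1). Over $\Omega_m\cap\{\rho\le\kappa\ell/4\}$ we get
$$\int\big(\ell_m^2|D_1|^2+|D_2-c_mD_1|^2\big)\le CE_m\ell_m^5\le CE\ell_m^{9/2}.\tag{6.5}$$

Away from the axis, $D_\mu=O(E)$ pointwise. Hence the pushforwards by $(\tilde x,\tilde w)$ of
$$E^{-1}|D_1|^2,\qquad E^{-1}\langle D_1,D_2-\tilde xD_1\rangle,\qquad E^{-1}|D_2-\tilde xD_1|^2$$
subconverge to measures $T,S,U$ on the interval $\{w=0\}$. They satisfy
$$T\ge0,\qquad U\ge0,\qquad U+2xS+x^2T\ge0.\tag{6.6}$$
On the interval $I_x$ centred at $x$ of length $\ell(x)$, estimate (6.5) gives
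$$T(I_x)\le C\ell^{5/2},\qquad U(I_x)\le C\ell^{9/2}.\tag{6.7}$$

Next, put $a'_{\mu\nu}=a_{\mu\nu}-\chi\bar a_{\mu\nu}$. By (5.1), Lemma 6.1, (6.3) and (6.5), the functions $E^{-1/2}a'_{\mu\nu}$ are locally bounded in $W^{1,2}$, hence in $L^{10/3}$. They tend to zero away from the axis. Therefore, locally,
$$\int(a'_{\mu\nu})^2=o(E).\tag{6.8}$$
Expanding products as we did for the $H_\mu$, we obtain $\{a_{\mu\nu}a_{\mu'\nu'}\psi\}=o(E)$.

Now set
$$a=a_{11},\qquad b=a_{12}-\tilde xa_{11},\qquad P=a_{22}-2\tilde xa_{12}+\tilde x^2a_{11}.$$
Then
$$|\nabla\tilde x|^2=1+a,\qquad\nabla\tilde x\cdot\nabla\tilde w=b,\qquad|\nabla\tilde w|^2=2\tilde w+P,\qquad\Delta\tilde w=4-a+f_2-\tilde xf_1.$$

By Lemma 6.2, the functionals $E^{-1}\{\psi\}$, $E^{-1}\{a\psi\}$, $E^{-1}\{b\psi\}$ and $E^{-1}\{P\psi\}$ subconverge to distributions $\mathsf m,\mathsf a,\mathsf b,\mathsf P$ supported in $\{w\ge0\}$. Testing the equations for $\Delta\tilde x$ and $\Delta\tilde w$ with $\psi$ gives
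$$\mathsf m(\psi_x)+\mathsf a(\psi_x)+\mathsf b(\psi_w)=0,$$
$$\mathsf m(2w\psi_w+4\psi)+\mathsf b(\psi_x)+\mathsf P(\psi_w)-\mathsf a(\psi)=0.$$
Apply the first identity to $2w\psi_w+4\psi$ and the second to $\psi_x$. Subtracting eliminates $\mathsf m$:
$$\mathsf a(2w\psi_{xw}+5\psi_x)+\mathsf b(2w\psi_{ww}+6\psi_w-\psi_{xx})-\mathsf P(\psi_{xw})=0.\tag{6.9}$$

On functions of $(x,w)$, the Euclidean Laplacian is $\Delta_0=\partial_x^2+2w\partial_w^2+4\partial_w$. The difference $\Delta\psi-\Delta_0\psi$ is linear in $a,b,P,f_1,f_2$, so it does not contribute to the limit of (6.4).

Pass to that limit, and use $\Delta_0(x\psi)=x\Delta_0\psi+2\psi_x$ and $\Delta_0(x^2\psi)=x^2\Delta_0\psi+4x\psi_x+2\psi$. The result is
$$\begin{aligned}\mathsf a(\Delta_0\psi)&\equiv2T(\psi),\\ \mathsf b(\Delta_0\psi)&\equiv2S(\psi)+2\mathsf a(\psi_x),\\ \mathsf P(\Delta_0\psi)&\equiv2U(\psi)+4\mathsf b(\psi_x)-2\mathsf a(\psi).\end{aligned}\tag{6.10}$$
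Here $\equiv$ means equality up to integration of $\psi$ against a smooth function on the corresponding domain in $\mathbb R^5$. These functions come from the limit of $E^{-1}(\overline{\mathrm{Ric}}-\lambda\bar g)$.

### 6.3 Convexity

**Lemma 6.3.** *As distributions, $U'=-4S$ and $U'''=12T'$.*

*Proof.* The system (6.9)–(6.10) is invariant under translation in $x$. Mollifying locally in $x$, we may assume that $T,S,U$ are smooth.

Identify distributions supported in $\{w\ge0\}$ with $SO(4)$-invariant distributions on $\mathbb R^5$, representing functions against the measure $w\,dw\,dx$. We have
$$\int_0^\infty(2w\psi_{ww}+4\psi_w)\,dw=-2\psi(x,0),$$
$$\Delta_0(w^k\log w)=2k(k+1)w^{k-1}\log w+(4k+2)w^{k-1}\qquad(k\ge0).$$

Solve the three equations (6.10) in turn, term by term, and apply elliptic regularity in $\mathbb R^5$ to the remainders. This shows that
$$\mathsf a=\frac{a_0(x)}w+a_1(x)\log w+\sum_{k=2}^Na_k(x)w^{k-1}\log w+\text{remainder},$$
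where the remainder is as smooth in $(x,w)$ as we wish if $N$ is large. The same form holds for $\mathsf b$ and $\mathsf P$, and
$$(a_0,b_0,P_0)=-(T,S,U).$$

The coefficients of $1/w$ in the last two equations of (6.10) give
$$b_0''+2b_1=-2a_0',\qquad P_0''+2P_1=-4b_0'-2a_0.\tag{6.11}$$

Insert the expansions in (6.9) and integrate by parts. As a distribution with respect to $dw\,dx$, its left side is
$$-(4b_0+P_0')\,\delta_{\{w=0\}}-(2b_1+P_1')\log w+\text{a bounded function}.$$
Thus $4b_0+P_0'=0$ and $2b_1+P_1'=0$.

The first relation says $U'=-4S$. With (6.11), it gives $P_1=-a_0$. The second relation then gives $2b_1=a_0'$, so $b_0''=-3a_0'$. Hence $U'''=-4S''=12T'$. ∎

**Proposition 6.4.** *$T=S=U=0$.*

*Proof.* By Lemma 6.3, $U''-12T$ is a constant $c$. Test it with a bump function on $I_x$ and let $x\to0$. By (6.7), $|c|x\le Cx^{5/2}$, so $c=0$.

Thus $U''=12T\ge0$, and $U$ is a nonnegative convex function. By (6.7), $U\le C\ell^{7/2}$. The last inequality in (6.6) becomes
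$$0\le U-\frac x2U'+\frac{x^2}{12}U''=\frac{x^5}{12}\Big(\frac U{x^3}\Big)''.$$
So $U/x^3$ is nonnegative, convex and $O(x^{1/2})$. If $L_\infty<\infty$, it tends to zero at both ends. If $L_\infty=\infty$, it tends to zero at $0$ and grows sublinearly. In both cases $U=0$, and then $S=T=0$. ∎

## 7. The bad ball does not exist

Put $\mathcal T_R=\pi^{-1}\{|x-1|\le\frac12,\ \rho\le R\varepsilon_*\}$. By Proposition 6.4 and (6.8), for each fixed $R$,
$$\int_{\mathcal T_R}\big(|H_1|^2+|H_2|^2+a^2\big)=o(\varepsilon_*^4).\tag{7.1}$$
We first use this at a typical point of the tube, and then carry the conclusion to $z_*$.

Consider any blow-up at scale $\varepsilon_*$ based in $\mathcal T_R$. All its volume ratios are at least $\theta$, by Bishop–Gromov comparison with scale $\ell$. By (a)–(c), its asymptotic volume ratio is within $C\eta_1$ of $\theta$.

**Step 1: a typical blow-up.** By averaging (7.1) and a diagonal argument, we can choose $z'$ over $\{|x-1|\le\frac14,\ \rho=2\varepsilon\}$ such that the mean of the integrand on $B_{R\varepsilon_*}(z')$ tends to zero for every $R$. Let $X'$ be the blow-up at $z'$. The functions $(\varphi_1-\varphi_1(z'))/\varepsilon_*$ converge to a function with parallel unit gradient. So $X'$ splits a line.

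Put $\phi=(\varphi_2-c\varphi_1-c')/\varepsilon_*^2$. Choose $c,c'$ so that, on the rescaled unit ball, $\phi$ has mean zero and $\nabla\phi$ is $L^2$-orthogonal to $\nabla\varphi_1$. The constants $c$ are bounded. Hence $\nabla^2\phi-g\to0$ in $L^2$ on every rescaled ball.

By the Poincaré inequality and (F5), $\nabla\phi$ is bounded on each rescaled ball by a multiple of $1+\|\nabla\phi\|_{L^2(B_1)}$. If this norm were unbounded, normalizing $\phi$ would give a second splitting. Then $X'=\mathbb R^5$ by (F3), contrary to its volume ratio.

So $\phi$ subconverges to a function with $\nabla^2\phi=g$. After adding a constant, $|\nabla\phi|^2=2\phi$ and $\Delta\phi=5$, and $X'$ is a cone [CC]. By (F3), $X'=C_{\Gamma'}$. For small $\eta_1$, the volume ratio forces $|\Gamma'|=|\Gamma|$.

**Step 2: transport.** Fix $\tau\in(0,\frac14)$ and let $r=\tau\varepsilon_*$. Choose a smooth nonincreasing $k\ge0$, constant near $0$ and supported in $[0,1)$, with $\int_{\mathbb R^5}k(|z|)\,dz=1$. Define
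$$F(z)=r^{-5}\int_Xk\big(\operatorname{dist}(z,z'')/r\big)\,dz''.$$
This is an average of volume ratios at scales at most $r$.

Move both endpoints of a minimizing geodesic $\gamma$ along $\nabla\varphi_1$. For almost every pair of endpoints, the derivative of their distance is $\int_\gamma H_1(\dot\gamma,\dot\gamma)$. Integrate by parts in $z''$, use $|\Delta\varphi_1|\le C|H_1|$, and apply the segment inequality. This gives
$$\int_{B_r}|\nabla\varphi_1\cdot\nabla F|\le C\int_{B_{4r}}|H_1|.\tag{7.2}$$

Let $G\ge0$ be smooth, with $G(\theta)>0$ and $G=0$ on $[\theta+\tau,\infty)$. By (b), over $|x-1|\le\frac12$ the function $G(F)$ is supported in $\mathcal T_R$, for some $R$ independent of $\tau$.

Let $\hat x$ be the lift of $x$. Let $\zeta$ be smooth, equal to $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Put
$$I(c)=\varepsilon_*^{-4}\int_{\mathcal D} G(F)\,\nabla\varphi_1\cdot\nabla\Big[\zeta\Big(\frac{\hat x-c}{\varepsilon_*}\Big)\Big].$$
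Integration by parts, (7.2), Cauchy–Schwarz and (7.1) give
$$|I(1)-I(\hat x(z'))|\le C_\tau\,\varepsilon_*^{-4}\int_{\mathcal T_{CR}}|H_1|=o(1).$$

On $X'=C_{\Gamma'}$, the limit of $F$ is constant along the parallel lines and equals $\theta$ on the axis. By (c), the limit of the rescaled $\hat x$ tends to opposite infinities at the two ends of each line in the support of $G(F)$. Hence
$$I(\hat x(z'))\to\pm\int_{\mathbb R^4/\Gamma'}G(F)\ne0.$$
So $I(1)\ne0$ eventually. There is therefore a point of $\mathcal T_R$ with $|\hat x-1|\le\varepsilon_*$ and $F<\theta+\tau$.

**Step 3: contradiction.** Let $X_*$ be the blow-up at $z_*$ at scale $\varepsilon_*$, which is comparable to $r_*$. If $\rho(\pi z_*)/\varepsilon_*\to\infty$, then $X_*=\mathbb R^5$ by (b). This contradicts (4.4).

Otherwise, Step 2 and Bishop–Gromov give, for every $\tau$, a point of $X_*$ whose volume ratio at scale $\tau$ is at most $\theta+\tau$. These points lie in a fixed bounded set. At a limit point $o$ as $\tau\to0$, every volume ratio equals $\theta$. So $X_*$ is a cone with vertex $o$ and density $\theta$.

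By admissibility, $\alpha(o,r)\le\eta$ for large $r$. A ball in $C_\Gamma$ with volume ratio close to $\theta$ is centred close to the axis, relative to its radius. Thus $\alpha_0(o,r)\le\Psi(\eta)\le\eta_\Gamma$. Lemma 3.1 gives $X_*=C_\Gamma$, so $\alpha(z_*,r_*)\to0$. This again contradicts (4.4), and Proposition 4.1 is proved. ∎

## 8. Proofs of the theorems

**Theorem B.** Take counterexamples with $\delta\to0$, scaled so that $d=1$. Since $\Theta(q)\le\theta$, Bishop–Gromov and volume convergence show that $q$ converges to a point of the axis. Corollary 3.2, applied at $p$ and at $q$, gives (4.1). By Proposition 4.1, $\mathcal D$ is eventually an orbifold. Its axis is the fixed set of $\Gamma$, hence a geodesic, and its ends are $p$ and $q$. This is a contradiction. ∎

**Theorem C.** By Corollary 3.2, $\alpha_0(p,r)\to0$ as $r\to0$. Matching approximations at consecutive scales, as in Section 4.1, distinguishes two half-axes at all small scales. As in the previous proof, a point $z\to p$ with $\Theta(z)\le\theta$ lies within $o(\operatorname{dist}(p,z))$ of one of them.

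Suppose such points $q_k\to p$ occur along one half-axis. After rescaling, the pairs $(p,q_k)$ satisfy (4.1). For large $k$, the spindle $\mathcal D$ between them is an orbifold. Near $p$, it contains a conical neighbourhood of that half-axis with fixed opening. So it contains all points of $\{\Theta\le\theta\}\setminus\{p\}$ on that side that are close enough to $p$. These points lie on its axis, because all other points of $\mathcal D$ are regular. This proves the first assertion.

If both sides carry an arc, choose points $q_\pm$ on the two arcs at equal distance from $p$, and let this distance tend to zero. After rescaling, the pairs $(q_+,q_-)$ satisfy (4.1), and $p$ converges to the midpoint of the axis between them. So $p$ eventually lies in their spindle, and is an orbifold point. ∎

**Theorem A.** The non-orbifold set is closed by definition. By (F4), only countably many of its points have no tangent cone that splits a line. By (F2) and (F3), each of the others has a tangent cone $C_\Gamma$.

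Let $\mathcal N_k$ be the set of non-orbifold points that have a tangent cone $C_\Gamma$ with $|\Gamma|=k$. All points of $\mathcal N_k$ have density $1/k$. By Theorem C, each of them is isolated in $\mathcal N_k$. Since $X$ is separable, every $\mathcal N_k$ is countable, and the theorem follows. ∎
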